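# Minimum-cut representations need doubly exponential size and are EXP-complete to recognize

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faenza, Foussoul and He characterized the objectives over stable matchings that are cut functions of a digraph on the rotations. We study the general problem, in which auxiliary vertices are allowed. We prove that some representable functions of $k$ variables need $2^{\Omega(2^k/\sqrt k)}$ auxiliary vertices. The same bound holds for mimicking networks (exact cut sparsifiers) with $k$ terminals, where the best previous lower bound was $2^{\Omega(k)}$. It matches the known upper bound up to the constant in the exponent. We also prove that recognizing representable functions from their full table of values is EXP-complete, and hence is not in P.

## 1. Introduction

The *terminal cut function* of a weighted undirected graph assigns to each set of terminals the minimum weight of a cut separating it from the other terminals. A *mimicking network* for the graph is any graph with the same terminal cut function.

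A function $g:2^T\to\mathbb R$ is *representable* if some digraph with nonnegative capacities, containing $T\cup\{s,t\}$, has the following property. Up to an additive constant, $g(S)$ is the minimum capacity of an $s$–$t$ cut whose source side meets $T$ in $S$. Vertices outside $T\cup\{s,t\}$ are *auxiliary*.

### Previous results

**Size.** Hagerup, Katajainen, Nishimura and Ragde [HKNR] showed that $k$-terminal graphs have mimicking networks with $2^{2^k}$ vertices. Chambers and Eppstein [CE] and Khan and Raghavendra [KhR] improved this to $2^{O(2^k/\sqrt k)}$. The best lower bound was $2^{\Omega(k)}$ [KrR, KhR, KPZ]. A doubly exponential bound was known only for networks obtained by merging vertices of the original graph [KhR, KPZ]. The gap is still recorded in November 2026 [ESW].

**Recognition.** Cut functions without auxiliary vertices have explicit characterizations [Cu, FP]. Faenza, Foussoul and He [FFH] gave one for objectives over stable matchings. With auxiliary vertices, Živný, Cohen and Jeavons [ZCJ] characterized the representable functions of four variables and showed that submodularity is not sufficient. Chen and Tan [CT] ask for a characterization of terminal cut functions.

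Terminal cut functions also form the holographic entropy cone [B+]. Avis and Hernández-Cuenca [AH, Problems 1 and 2] ask whether $2^{\mathrm{poly}(k)}$ vertices always suffice. They also ask for the complexity of testing membership in this cone and validity of inequalities on it. I know of no earlier hardness result for either problem with the full vector as input.

### New results

**Theorem 1.** There is $c>0$ such that, for all large $k$:

1. Some graph with $k$ terminals has no mimicking network with fewer than $2^{c2^k/\sqrt k}$ vertices.
2. Some representable function of $k$ variables has no representation with fewer than $2^{c2^k/\sqrt k}$ auxiliary vertices.

In both settings the worst-case size is therefore $2^{\Theta(2^k/\sqrt k)}$.

**Theorem 2.** Consider either the cone of terminal cut functions or the cone of representable functions. Inputs are rational vectors with all $2^k$ coordinates listed.

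1. Deciding whether a linear inequality is valid on the cone is EXP-complete under polynomial-time many-one reductions.
2. Deciding membership in the cone is EXP-complete under polynomial-time Turing reductions.

Since $\mathrm P\ne\mathrm{EXP}$, neither cone has a characterization that can be checked in time polynomial in the size of the table.

For stable matchings, define an *extended witness* as a witness digraph in the sense of [FFH] that may also have auxiliary vertices. The value of a set of rotations is minimized over the placement of these vertices.

**Corollary 3.** For instances with $r$ rotations, a smallest extended witness, when one exists, has worst-case size $2^{\Theta(2^r/\sqrt r)}$. Deciding whether one exists is EXP-hard, even if the objective is tabulated over all stable matchings.

**Method.** Every vertex of a network has a *state*, which records its side in certain minimum cuts. Tight submodular inequalities force the states in one region of the network to satisfy a CNF formula, and force adjacent states to be compatible. The formula can have $\Omega(2^k/\sqrt k)$ variables. Encoding a binary counter gives Theorem 1. Encoding an exponentially large linear program gives Theorem 2.

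The cut arguments are standard uncrossing. The set-valued states are inspired by Hom complexes, and the counter by exponentially long reconfiguration paths in satisfiability [GKMP].

## 2. Preliminaries

A *network* $H$ on $T$ is an undirected graph containing $T\cup\{s,t\}$, with edge weights $w\ge0$. An *$S$-cut* is a vertex set $X$ with $X\cap(T\cup\{s,t\})=S\cup\{s\}$. Write $\delta(X)$ for its weight, $f_H(S)$ for the minimum weight of an $S$-cut, and
$$\operatorname{exc}(X)=\delta(X)-f_H(S)\ge0.$$

An *energy* in Boolean variables is an affine function plus a nonnegative combination of terms $(z_u-z_v)^+$. Directed cut capacities are energies. Since
$$2(z_u-z_v)^+=|z_u-z_v|+z_u-z_v,\qquad z=|z-0|,\qquad -z=|z-1|-1,$$
every energy is, up to a constant, an undirected cut weight, with $z_s=1$ and $z_t=0$. So the representable functions are exactly the functions $f_H+\text{constant}$, and the conversion adds no vertices.

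We use linear forms in a function $f$, and omit $f$ when it is clear. All our forms have coefficient sum zero, so they ignore additive constants. Put
$$\Delta(S,S')=f(S)+f(S')-f(S\cap S')-f(S\cup S').$$
For an $S$-cut $X$ and an $S'$-cut $X'$, submodularity of $\delta$ gives
$$\operatorname{exc}(X\cap X')+\operatorname{exc}(X\cup X')\le\operatorname{exc}(X)+\operatorname{exc}(X')+\Delta(S,S').\tag{1}$$
In particular, $\Delta\ge0$ on networks. Also, $\Delta=0$ for nested sets. It follows that there is a unique smallest minimum $S$-cut $X(S)$, and that $X(S)$ is monotone in $S$.

Merging auxiliary vertices that belong to the same sets $X(S)$ preserves $f_H$. This leaves at most one auxiliary vertex for each monotone Boolean function on $2^T$. There are $2^{O(2^{|T|}/\sqrt{|T|})}$ such functions [Kl], which is the known upper bound.

## 3. Encoding a large graph with few terminals

### 3.1 Descriptions and layouts

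A *description* consists of:

- a set $\mathcal K$ of *colours*, with a subset $E$ of *ports*;
- a finite set of Boolean variables, containing disjoint *registers* $V_\kappa$ for $\kappa\in\mathcal K$, where ports have empty registers;
- a CNF $\Phi_{\kappa\lambda}$, without tautological clauses, for each unordered pair of distinct colours.

It describes a graph $\Gamma$ with vertices $(\kappa,x)$, where $x\in\{0,1\}^{V_\kappa}$. For $\kappa\ne\lambda$, the vertices $(\kappa,x)$ and $(\lambda,x')$ are adjacent if some assignment extending $x$ and $x'$ satisfies $\Phi_{\kappa\lambda}$. An unspecified formula consists of the empty clause and gives no edges. Each port is a single vertex. We use only bipartite graphs $\Gamma$.

A *layout* in $N=[n]$ gives each variable $\xi$ a *location* $A(\xi)\subseteq N$ and a *type* $\theta(\xi)\in[b]$. For a set $C$ of variables, let $A(C)$ be the union of their locations. We require:

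> **(L)** If $C$ is a singleton or the variable set of a clause, then each $\xi\in C$ is the only variable of its type whose location is contained in $A(C)$.

Throughout, $b$ and $|\mathcal K|$ are absolute constants.

### 3.2 States

Let $\Sigma=\mathcal K\sqcup([b]\times\{0,1\})$. A *state* is a monotone map $y:2^N\to2^\Sigma$. It passes a *positive test* $(A,Q)$ if $y(A)\cap Q\neq\emptyset$. It passes a *negative test* $(A,Q)$ if $Q\not\subseteq y(A)$. Our tests are:

- the positive test $(\emptyset,\mathcal K)$;
- for each variable $\xi$, the positive test $(A(\xi),\{\theta(\xi)\}\times\{0,1\})$;
- for each $\xi\in V_\kappa$, the negative test $(A(\xi),\{\kappa\}\cup(\{\theta(\xi)\}\times\{0,1\}))$;
- for each clause of $\Phi_{\kappa\lambda}$, with variable set $C$ and falsifying assignment $\epsilon$, the negative test $(A(C),\{\kappa,\lambda\}\cup\{(\theta(\xi),\epsilon_\xi):\xi\in C\})$.

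A state is *legal* if it passes every test. States $y,y'$ are *compatible* if $y(A)\cap Q$ and $y'(A)\cap Q$ are nested for every test $(A,Q)$. For each port $e$, the constant state $\sigma_e=\{e\}\cup([b]\times\{0,1\})$ is legal.

For a legal state $y$, put $\omega_y(\xi)=\{i:(\theta(\xi),i)\in y(A(\xi))\}$. This set is nonempty. If $\kappa\in y(\emptyset)$, monotonicity and the third family of tests make $\omega_y$ single-valued on $V_\kappa$. So $y$ determines a vertex of $\Gamma$ of colour $\kappa$. Let $\operatorname{face}(y)$ be the set of these vertices.

The fourth family of tests shows that any selection from $\omega_y$ satisfies $\Phi_{\kappa\lambda}$ whenever $\kappa,\lambda\in y(\emptyset)$. Thus a face is a nonempty clique, so it is a vertex or an edge of $\Gamma$. Nestedness on the positive tests shows that **compatible legal states have nested faces**. Also, $\operatorname{face}(\sigma_e)=\{e\}$.

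Conversely, for a colour set $D$ and a set-valued assignment $\omega$, define the state
$$[D,\omega](A)=D\cup\{(\theta(\xi),i):A(\xi)\subseteq A,\ i\in\omega(\xi)\}.$$
We construct a subdivision $\widehat\Gamma$ of $\Gamma$ and give each of its vertices $u$ a state $y_u$:

- A port $e$ gets $\sigma_e$.
- Any other vertex $(\kappa,x)$ gets $[\{\kappa\},\omega]$, where $\omega$ equals $x$ on $V_\kappa$ and $\{0,1\}$ elsewhere.
- An edge between colours $\kappa,\lambda$, witnessed by a full assignment $\zeta$, is subdivided by three vertices. Their states, in order, are $[\{\kappa\},\zeta]$, $[\{\kappa,\lambda\},\zeta]$ and $[\{\lambda\},\zeta]$.

By (L), all these states are legal. Of any two adjacent states, one contains the other pointwise.

### 3.3 Terminals and linear forms

Let $K^+=\{r^+:r\subseteq\Sigma\}$ and $K^-=\{r^-:r\subseteq\Sigma\}$. The terminal set is
$$T=N\sqcup K^+\sqcup K^-\sqcup E,\qquad |T|=n+O(1).$$
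The *label* of $r^\pm$ is $r$, and the label of a port $e$ is $\sigma_e$. For $A\subseteq N$, $Q\subseteq\Sigma$ and $1\le j\le|Q|$, define
$$S(A,Q,j)=A\cup\{\text{terminals outside $N$ whose label has at least $j$ elements in $Q$}\}.$$
Write $S(A,a)=S(A,\{a\},1)$ for $a\in\Sigma$, and put
$$p(A)=A\cup K^-\cup E,\qquad q(A)=A\cup K^-.$$

Define the linear forms
$$\alpha(A,Q)=\sum_{a\in Q}f(S(A,a))-\sum_{j=1}^{|Q|}f(S(A,Q,j)),$$
$$\begin{aligned}\eta_0={}&\sum_{(A,Q)\text{ positive}}\big[\alpha(A,Q)+\Delta(S(A,Q,1),q(A))\big]\\&+\sum_{(A,Q)\text{ negative}}\big[\alpha(A,Q)+\Delta(S(A,Q,|Q|),p(A))\big],\end{aligned}$$
and, for a port $e$,
$$\gamma_e=f(p(\emptyset)\setminus\{e\})+f(q(N)\cup\{e\})-f(p(\emptyset))-f(q(N)).$$

### 3.4 From networks to states

Let $H$ be any network on $T$. Give each vertex $u$ the state
$$y_u(A)=\{a\in\Sigma:u\in X(S(A,a))\}.$$
This map is monotone, and $y_e=\sigma_e$ for every port $e$.

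Fix $A$ and $Q$. The set $Z_j=\{u:|y_u(A)\cap Q|\ge j\}$ is an $S(A,Q,j)$-cut. Consider an edge $uv$, and put $r=y_u(A)\cap Q$ and $r'=y_v(A)\cap Q$. The edge crosses $|r\triangle r'|$ of the cuts $X(S(A,a))$ with $a\in Q$. It crosses $\big||r|-|r'|\big|$ of the cuts $Z_j$. The first count equals the second if $r,r'$ are nested, and exceeds it by at least 2 otherwise. Let $B(A,Q)$ be the set of edges for which they are not nested. Then
$$\sum_j\operatorname{exc}(Z_j)+2w(B(A,Q))\le\alpha(A,Q).\tag{2}$$

**Lemma 4 (extraction).** Every network $H$ has a $p(\emptyset)$-cut $P$, a $q(N)$-cut $R$ and an edge set $B$ such that
$$\operatorname{exc}(P)+\operatorname{exc}(R)+2w(B)\le\eta_0(f_H).$$
Every vertex of $U=P\setminus R$ has a legal state, and every edge outside $B$ joins compatible states. The terminals in $U$ are exactly the ports.

*Proof.* Let $B$ be the union of the sets $B(A,Q)$ over all tests. For a test $\tau=(A,Q)$, put
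$$Y_\tau=\begin{cases}Z_1\cup X(q(A))&\text{if $\tau$ is positive,}\\ Z_{|Q|}\cap X(p(A))&\text{if $\tau$ is negative.}\end{cases}$$
By (1) and (2), $\sum_\tau\operatorname{exc}(Y_\tau)+2w(B)\le\eta_0$.

Each $\sigma_e$ is legal. Hence $Y_\tau\cap T\supseteq p(\emptyset)$ for positive tests, and $Y_\tau\cap T\subseteq q(N)$ for negative tests. Define
$$P=X(p(\emptyset))\cap\bigcap_{\tau\text{ positive}}Y_\tau,\qquad R=X(q(N))\cup\bigcup_{\tau\text{ negative}}Y_\tau.$$
These are cuts of the required kinds. Repeated use of (1), with nested terminal sets, gives $\operatorname{exc}(P)+\operatorname{exc}(R)\le\sum_\tau\operatorname{exc}(Y_\tau)$.

Let $u\in U$. By monotonicity, $u$ lies in every $X(p(A))$ and in no $X(q(A))$. For a positive test, $u\in Y_\tau$ therefore implies $u\in Z_1$. For a negative test, $u\notin Y_\tau$ implies $u\notin Z_{|Q|}$. So $y_u$ is legal. ∎

### 3.5 From states to networks

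Call $S\subseteq T$ *regular* if $\Lambda^+=\{r:r^+\in S\}$ and $\Lambda^-=\{r:r^-\in S\}$ are closed under supersets and $\Lambda^+\subseteq\Lambda^-$. Unions and intersections of regular sets are regular. All sets in our linear forms are regular.

For regular $S$, put $A=S\cap N$. Call $z\in\{0,1\}^{V(\widehat\Gamma)}$ *admissible at $S$* if $z_e=[e\in S]$ for each port $e$, and
$$[y_u(A)\in\Lambda^+]\le z_u\le[y_u(A)\in\Lambda^-]\tag{3}$$
for every other vertex $u$. Here brackets denote indicators.

**Lemma 5 (realization).** Let $\mathcal E$ be an energy on $V(\widehat\Gamma)$ whose pair terms lie on edges of $\widehat\Gamma$. Let $L$ exceed the sum of the absolute values of its coefficients. Let $\varphi(S)$ be the minimum of $\mathcal E$ over assignments admissible at $S$.

There is a network $G$ of total weight $O(n2^nL|V(\widehat\Gamma)|)$ with $f_G=\varphi+m$ on regular sets. The function $m$ is affine in the indicator vector of $S$ for each fixed $S\cap N$. It is constant on the sets with $S\cap(K^+\cup K^-)=K^-$. Moreover, $\eta_0$ and every $\alpha(A,Q)$ vanish on $f_G$.

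*Proof.* Give each terminal a variable indicating membership in $S$. For $A'\subseteq N$ and $r\subseteq\Sigma$, introduce two gates:

- $g_{A',r}$ is the AND of $r^+$ and the terminals in $A'$;
- $h_{A',r}$ is the OR of $r^-$ and the terminals in $N\setminus A'$.

We use the standard gate energies (compare [Rh, ZCJ]), with sums over the inputs:
$$2\sum_i(g-z_i)^+-g,\qquad 2\sum_i(z_i-h)^++h.$$
Each is minimized by the correct output, with margin at least 1. The minimum values are $-g$ and $h$.

Add these energies to $\mathcal E$ with weight $L(|V(\widehat\Gamma)|+1)$. For every non-port $u$ and every $A'$, also add the penalty
$$L(g_{A',y_u(A')}-z_u)^++L(z_u-h_{A',y_u(A')})^+.$$
Let $G$ be the corresponding network.

A gate occurs in at most one penalty for each $u$. Hence all gates are correct in every minimizer. By monotonicity of $y_u$, the penalties then vanish exactly when (3) holds. For regular $S$, a violation of (3) can be repaired by flipping $z_u$, and this lowers the total energy. Thus $f_G=\varphi+m$, where $m$ is a constant plus a multiple of $\sum(h-g)$.

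For fixed $S\cap N$, each gate is constant or equals a single terminal variable. If $S\cap(K^+\cup K^-)=K^-$, every $g$ is 0 and every $h$ is 1. This proves the claims about $m$. In particular, $m$ contributes nothing to $\alpha$ or $\eta_0$.

At $S(A,Q,j)$, the only admissible assignment is $z_u=[\,|y_u(A)\cap Q|\ge j\,]$. Adjacent states are pointwise nested, so $\mathcal E$ agrees with a single affine function on all assignments of this form. The identity
$$\sum_{a\in Q}[a\in r]=\sum_{j=1}^{|Q|}[\,|r\cap Q|\ge j\,]$$
now gives $\alpha(A,Q)=0$.

For a negative test, put $S=S(A,Q,|Q|)$. Legality forces $z\equiv0$ at both $S$ and $S\cap p(A)$. The admissible assignments at $S\cup p(A)$ and at $p(A)$ coincide. So $\Delta(S,p(A))=0$.

For a positive test, put $S=S(A,Q,1)$. Legality forces $z\equiv1$ at both $S$ and $S\cup q(A)$. The admissible assignments at $S\cap q(A)$ and at $q(A)$ coincide. So $\Delta(S,q(A))=0$. ∎

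## 4. Proof of Theorem 1

The next lemma lets us lay out a counter with $\Omega(2^n/\sqrt n)$ bits.

**Lemma 6.** For large $n$, there are sets $A_0,\dots,A_M\subseteq[n]$ with $M\ge2^n/(12\sqrt n)$, and a map $\chi$ from $\{0,\dots,M\}$ to a set of constant size, with the following property. If $1\le i\le M$, $j\in\{i-1,i\}$, $\chi(l)=\chi(j)$ and $A_l\subseteq A_{i-1}\cup A_i$, then $l=j$.

*Proof.* Identify sets with binary words. Let $\beta_j$ be the empty word for $j<32$, and let $\beta_j=(01)^{\lfloor j/8\rfloor}10$ otherwise. Its length is less than $j$.

A *$j$-move* exchanges unequal symbols in positions $j,j+1$ of a word that begins with $\beta_j$. Its *class* records its direction, $01\to10$ or $10\to01$. The class also records $j$ if $j<32$, and $32+(j\bmod 8)$ otherwise. There are constantly many classes, and moves are reversible.

*Separation.* Suppose a $j$-move $A\to A'$ and an $l$-move $C\to C'$ have the same class, with $|C|=|A|$ and $C\subseteq A\cup A'$. We claim that they are the same move.

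If $j\ne l$, then both are at least 32 and $\lfloor j/8\rfloor\ne\lfloor l/8\rfloor$. In some two-symbol block, one of $\beta_j,\beta_l$ reads $01$ and the other reads $10$. This contradicts $C\subseteq A\cup A'$. So $j=l$. The directions agree, so $C\subseteq A$, and hence $C=A$. By reversing the moves, the same conclusion follows from $C'\subseteq A\cup A'$.

*Connectivity.* Call a word *good* if each prefix of length $i\ge32$ has at least $i/4$ zeros and at least $i/4$ ones. Let $W(j,h)$ be the set of good words of length $j$ with $h$ ones. We show by induction on $j$ that each nonempty $W(j,h)$ is connected by moves. This is trivial for $j=1$.

A nonempty $W(j+1,h)$ is the union of $W(j,h)0$ and $W(j,h-1)1$. Suppose both parts are nonempty. It suffices to find a word $u$ with $h-1$ ones and $j-h$ zeros, beginning with $\beta_j$, such that $u0$ and $u1$ are good. The move $u10\to u01$ then joins the two parts.

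For $j<32$, any word with these counts works. For $j\ge32$, nonemptiness gives $h-1\ge j/4$ and $j-h\ge j/4$. Start with $\beta_j$, which uses at most $j/4$ of each symbol. Append blocks $01$ until one symbol runs out, and then append the remaining symbols. A prefix of length $i$ of $u0$ or $u1$ has at least $\min(\lfloor i/2\rfloor,j/4)$ of each symbol. So both words are good.

*Counting.* By Hoeffding's inequality, a uniformly random word of length $n$ fails to be good with probability at most $2\sum_{i\ge32}e^{-i/8}<1/2$. By Chebyshev's inequality, its number of ones is within $\sqrt n$ of $n/2$ with probability at least $3/4$. Hence some $W(n,h)$ has at least $2^n/(12\sqrt n)$ elements.

Take a spanning tree of this set. Let $A_0,\dots,A_M$ be a walk that traverses each tree edge exactly once in each direction. Let $\chi(i)$ record the classes of the moves entering and leaving position $i$, with blanks at the two ends. No directed move is repeated. Separation, applied to outgoing moves when $j=i-1$ and to incoming moves when $j=i$, proves the lemma. ∎

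**The counter.** Use ports $e_0,e_1$ and two more colours $\kappa,\lambda$, with registers $x_1,\dots,x_M$ and $x'_1,\dots,x'_M$. Introduce carry variables $d_0,\dots,d_M$. Let $\Phi_{\kappa\lambda}$ express
$$x_i+d_{i-1}=x'_i+2d_i\quad(1\le i\le M),\qquad d_M=0,$$
with each equation written as clauses on its own variables. Reading registers as integers, $(\kappa,x)$ is adjacent to $(\lambda,x')$ exactly when $x'\in\{x,x+1\}$.

Using unit clauses, join $e_0$ to $(\kappa,0)$ and $e_1$ to $(\kappa,2^M-1)$. The resulting graph $\Gamma$ is a tree. Its $e_0$–$e_1$ path contains all $2^M$ vertices of colour $\kappa$.

Place $x_i,x'_i,d_i$ at $A_i$, with types $(x,\chi(i))$, $(x',\chi(i))$ and $(d,\chi(i))$. Lemma 6 gives (L).

**Small networks satisfy $\gamma_{e_1}\le\eta_0$.** Let $H$ have fewer than $2^M$ auxiliary vertices, and apply Lemma 4. Let $C$ be the component of $e_1$ in $H[U]-B$.

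We claim that $e_0\notin C$. Along any path in $H[U]-B$, consecutive faces are nested, so the union of the faces is connected in $\Gamma$. For an $e_1$–$e_0$ path, this union would contain all $2^M$ vertices of colour $\kappa$. Each face contains at most one of them, and the faces of ports contain none. The path would therefore need $2^M$ auxiliary vertices, which proves the claim.

Thus $P\setminus C$ is a $(p(\emptyset)\setminus\{e_1\})$-cut, and $R\cup C$ is a $(q(N)\cup\{e_1\})$-cut. An edge from $C$ to a vertex outside $U$ crosses these two cuts no more often than it crosses $P$ and $R$. Every edge from $C$ to $U\setminus C$ lies in $B$. Therefore
$$\delta(P\setminus C)+\delta(R\cup C)\le\delta(P)+\delta(R)+2w(B).$$
Lemma 4 now gives $\gamma_{e_1}(f_H)\le\eta_0(f_H)$.

**Some network violates this inequality.** Apply Lemma 5 to $\mathcal E=\sum|z_u-z_v|$, summed over the edges of the $e_0$–$e_1$ path in $\widehat\Gamma$. At the four sets occurring in $\gamma_{e_1}$, condition (3) is vacuous and $m$ is constant. So $\varphi=|z_{e_0}-z_{e_1}|$ at these sets, and
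$$\gamma_{e_1}(f_G)=2,\qquad\eta_0(f_G)=0.$$

Every network $H$ with $f_H=f_G+\text{constant}$ therefore has at least $2^M$ auxiliary vertices. Since $|T|=n+O(1)$, this proves part 2. Treating $s$ and $t$ as two further terminals proves part 1. ∎

## 5. Proof of Theorem 2

### 5.1 Both problems are in EXP

By merging vertices, we may assume that the vertices are all the maps $2^T\to\{0,1\}$, and that the coordinate cut for $S$ is a minimum $S$-cut. Minimality is certified by a flow saturating that cut. These are linear conditions on the edge weights and the flows. So each cone is a projection of a linear system of size $2^{O(2^k)}$. Linear programming solves both problems in exponential time.

For hardness, fix a language in EXP and an input. Below, "poly" refers to the length of this input.

### 5.2 A transport problem that tolerates errors

For a relation $J$ on $\Omega$, let $J(Z)$ be the set of successors of elements of $Z$.

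**Lemma 7.** In polynomial time, one can construct circuits for five relations $J_1,\dots,J_5$ on $\Omega=\{0,1\}^{\mathrm{poly}}$, and an element $o\in\Omega$, with the following properties.

- For a yes-input, some $\mu:\Omega\to[0,2^{\mathrm{poly}}]$ has $\mu(o)=1$ and satisfies $\mu(Z)\le\mu(J_i(Z))$ for all $Z\subseteq\Omega$ and all $i$.
- For a no-input and any $\varepsilon\ge0$, every $\mu\ge0$ satisfying $\mu(Z)\le\mu(J_i(Z))+\varepsilon$ for all $Z,i$ has $\mu(o)\le2^{\mathrm{poly}}\varepsilon$.

*Proof.* We use the following theorem of Feige and Kilian [FK]. Every language in EXP has a probabilistic polynomial-time referee who exchanges private messages with two players. On yes-inputs, the first player can guarantee acceptance with probability at least $2/3$. On no-inputs, the second player can hold this probability to at most $1/3$.

Pad the game so that the number of rounds and the message lengths are fixed, and each player receives a question and gives an answer in every round. Let $\rho\in\{0,1\}^\ell$ be the referee's coins. Let $\sigma$ and $\tau$ range over the two players' question–answer histories. A triple $(\sigma,\tau,\rho)$ with complete histories is *accepting* if it is consistent with the referee and leads to acceptance.

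Following the sequence form of a game [KMS], consider these inequalities in nonnegative variables. Here $q$ ranges over questions and $a$ over answers, and the histories in (ii) are complete.
$$\begin{aligned}
&\text{(i)}&&\textstyle\sum_a x_{\sigma qa}\le x_\sigma,\\
&\text{(ii)}&&x'_{\sigma\rho}\le x_\sigma,\qquad v_\tau\le\textstyle\sum_{(\sigma,\rho):\,(\sigma,\tau,\rho)\text{ accepting}}x'_{\sigma\rho},\\
&\text{(iii)}&&v_{\tau q}\le v_{\tau qa},\qquad v_\tau\le\textstyle\sum_qv_{\tau q},\\
&\text{(iv)}&&x_\emptyset\le u_\rho,\qquad\textstyle\sum_{\rho:\,\rho_1=0}u_\rho\le v_\emptyset.
\end{aligned}$$

For a strategy of the first player, let $x_\sigma$ be the product of its answer probabilities along $\sigma$. Then (i) holds. By backward induction, the largest $v_\emptyset$ permitted by (ii) and (iii) is $2^\ell$ times the acceptance probability against a best response. So a yes-input has a solution with $x_\emptyset=1$ and all entries at most $2^{\mathrm{poly}}$.

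Conversely, any $x$ satisfying (i) is dominated by $x_\emptyset$ times the vector of some strategy. On a no-input, (i)–(iii) therefore imply $v_\emptyset\le2^\ell x_\emptyset/3$.

Suppose all the inequalities hold up to an error $\varepsilon$. Keep $x_\emptyset$ fixed and lower the other variables until (i)–(iii) hold exactly. First treat $x$ from the root, then $x'$, then $v$ from the leaves. There are polynomially many stages, and each inequality has at most $2^{\mathrm{poly}}$ terms. Hence each variable drops by at most $2^{\mathrm{poly}}\varepsilon$. On a no-input, (iv) gives
$$2^{\ell-1}x_\emptyset\le2^\ell x_\emptyset/3+2^{\mathrm{poly}}\varepsilon,$$
and so $x_\emptyset\le2^{\mathrm{poly}}\varepsilon$.

It remains to put the system in transport form. Write it as $\sum_jC_{ij}\xi_j\le0$, with rows $i\in\{0,1\}^h$ for a polynomial $h$. The entries $C_{ij}\in\{0,\pm1\}$ are computable in polynomial time. Let $\Omega$ encode the pairs $(j,\nu)$, where $\nu$ is a binary word of length at most $h$. Let $o$ pair the index of $x_\emptyset$ with the empty word. Impose five families of conditions:
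$$\mu(j,\nu0)\le\mu(j,\nu),\quad\mu(j,\nu1)\le\mu(j,\nu),\quad\mu(j,\nu)\le\mu(j,\nu0),\quad\mu(j,\nu)\le\mu(j,\nu1),$$
$$\mu\{(j,i):C_{ij}=1\}\le\mu\{(j,i):C_{ij}=-1\}\quad\text{for each row }i.$$

Each condition has the form $\mu(F)\le\mu(F')$. Within one family, the sets $F$ are pairwise disjoint, and so are the sets $F'$. Define that family's relation by relating each element of $F$ to all of $F'$. Relate every element lying in no $F$ to all of $\Omega$. The inequalities $\mu(Z)\le\mu(J(Z))$ are then equivalent to the conditions of the family.

An exact solution $\xi$ gives $\mu(j,\nu)=\xi_j$, with mass zero on unused strings. Conversely, if $\mu$ has error $\varepsilon$, its values at the empty word solve the system with error $2^{\mathrm{poly}}\varepsilon$. ∎

### 5.3 The graph and the inequality

Take sixteen colours, called *classes*, each with a register holding an element of $\Omega$. Arrange them in five directed cycles
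$$0\to(i,1)\to(i,2)\to(i,3)\to0\qquad(1\le i\le5).$$
The first three arcs of cycle $i$ carry the identity relation, and the last carries $J_i$. For an arc $\kappa\to\lambda$, join $(\kappa,x)$ to $(\lambda,x')$ when $(x,x')$ lies in its relation.

Call the classes $0$ and $(i,2)$ *lower*, and the others *upper*. For each class $\kappa$, add a port $e_\kappa$ on the opposite side, adjacent to the whole class. Add one more upper port $e$, adjacent only to $(0,o)$. This defines a bipartite graph $\Gamma$.

**Layout.** Encode adjacency by circuits of bounded fan-in and fan-out, with one variable for each gate. This gives 3-CNFs in which every variable occurs boundedly often. Greedy colouring assigns constantly many types, distinct within each clause.

For locations we use a superimposed code [KS]. At most $2^d64^{2d/3}=32^d$ words of $[64]^d$ agree with a given word in $d/3$ or more places. So a greedy search finds $2^d$ words that pairwise agree in fewer than $d/3$ places. Viewed as subsets of $[d]\times[64]$, none is covered by three others. Take $d$ logarithmic in the number of variables, and use these sets as locations. Then (L) holds and $2^{|T|}$ is polynomial.

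**The inequality.** An *upset* is a set of vertices of $\Gamma$ that contains all neighbours of its lower vertices. For each arc $a=(\kappa\to\lambda)$, define a colour set $W_a$:

- If $\kappa$ is upper, $W_a$ consists of all upper classes and upper ports, the class $\lambda$, and all lower ports except $e_\kappa$.
- If $\kappa$ is lower, $W_a$ consists of all upper classes except $\lambda$, together with $e_\kappa$ and $e$.

We also write $W_a$ for the set of vertices with these colours, which is an upset. Put $S_a=S(\emptyset,W_a,1)$. Put $S'_a=p(\emptyset)$ if $\kappa$ is upper, and $S'_a=q(\emptyset)$ otherwise. Define
$$\eta=\eta_0+\Delta(p(\emptyset),q(N))+\sum_a\big[\alpha(\emptyset,W_a)+\Delta(S_a,S'_a)\big].$$
Every summand is nonnegative on networks.

**Proposition 8.** For a yes-input, some network $G$ of total weight $2^{\mathrm{poly}}$ has $\eta=0$ and $\gamma_e=1$. For a no-input, every network satisfies $\gamma_e\le D\eta$, where $D=2^{\mathrm{poly}}$ depends only on the input length.

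### 5.4 Proof for yes-inputs

Take $\mu$ from Lemma 7. Put $c(\kappa,x)=\mu(x)$ on upper classes, $c(\kappa,x)=-\mu(x)$ on lower classes, and $c=0$ on ports. Orient each subdivided edge from its lower end to its upper end. Apply Lemma 5 to
$$\mathcal E=\sum_{v\in V(\Gamma)}c(v)z_v+\Big(1+\sum_v|c(v)|\Big)\sum_{u\to u'}(z_u-z_{u'})^+.$$

An assignment for which the last sum vanishes restricts to an upset of $\Gamma$. Conversely, each upset $W$ extends to such an assignment by $z_u=[\operatorname{face}(y_u)\cap W\ne\emptyset]$, with energy $c(W)$. Every assignment with a nonzero last sum costs more than all of these. At $S_a$, the only admissible assignment is the extension of $W_a$.

An upset containing all ports contains all upper classes, so $V(\Gamma)$ minimizes $c$ among such upsets. An upset containing no ports has no lower vertices, so $\emptyset$ minimizes $c$ among those. Consequently
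$$\varphi(p(A))=\varphi(S_a\cup p(\emptyset))=c(V(\Gamma)),\qquad\varphi(q(A))=\varphi(S_a\cap q(\emptyset))=0.$$
In particular, $\Delta(p(\emptyset),q(N))=0$.

Consider an arc $a=(\kappa\to\lambda)$.

- Suppose $\kappa$ is upper. Then $\varphi(S_a\cap p(\emptyset))$ is the minimum of $c$ over upsets contained in $W_a$ with the same ports. Such an upset deletes a set $Z$ from class $\kappa$ and a superset of its neighbours from class $\lambda$. By Lemma 7, this cannot lower $c$. So the minimum is $c(W_a)$.
- Suppose $\kappa$ is lower. Then $\varphi(S_a\cup q(\emptyset))$ is the minimum of $c$ over upsets containing $W_a$ with the same ports. Such an upset adds a set $Z$ from class $\kappa$ and a superset of its neighbours from class $\lambda$. Again the minimum is $c(W_a)$.

In both cases $\Delta(S_a,S'_a)=0$. Together with Lemma 5, this gives $\eta(f_G)=0$.

Removing $e$ from $p(\emptyset)$ forces the removal of $(0,o)$, at cost $\mu(o)=1$. Adding $e$ to $q(N)$ leaves the optimum unchanged, because the absent port $e_0$ still excludes class $0$. Thus $\gamma_e(f_G)=1$.

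### 5.5 Proof for no-inputs

Let $H$ be any network, and apply Lemma 4. For $u\in U$, let $\pi(u)$ be the upper vertex of $\operatorname{face}(y_u)$ if there is one, and its only vertex otherwise. The map $\pi$ sends the ends of each edge of $H[U]-B$ to equal or adjacent vertices. Call such an edge *active* if the images differ.

For $u\in U$, give each incident edge $uv$ a sign at $u$:

- $+1$ if $v\notin P$, or if the edge is active and $\pi(u)$ is upper;
- $-1$ if $v\in P\cap R$, or if the edge is active and $\pi(u)$ is lower;
- $0$ otherwise.

For $Z\subseteq V(\Gamma)$, let $c(Z)$ be the sum of the signed edge weights at the vertices of $\pi^{-1}(Z)$.

**Claim.** Let $W'\subseteq W$ be upsets, and put $Z=W\setminus W'$.

(a) If $X\subseteq P$ and $X\cap U=\pi^{-1}(W)$, then $\delta(X\setminus\pi^{-1}(Z))\le\delta(X)-c(Z)+w(B)$.

(b) If $X\supseteq P\cap R$ and $X\cap U=\pi^{-1}(W')$, then $\delta(X\cup\pi^{-1}(Z))\le\delta(X)+c(Z)+w(B)$.

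*Proof.* Edges inside $\pi^{-1}(Z)$ contribute zero to $c(Z)$ and stay uncut. Consider an edge from $u\in\pi^{-1}(Z)$ to a vertex $v$ outside this set. Its sign is zero only if it lies in $B$.

In (a), sign $+1$ implies $v\notin X$. Indeed, either $v\notin P$, or $\pi(v)$ is a lower neighbour of $\pi(u)$ and so lies in neither $W'$ nor $Z$. Such an edge leaves the cut.

In (b), sign $-1$ implies $v\in X$. Indeed, either $v\in P\cap R$, or $\pi(v)$ is an upper neighbour of $\pi(u)$ and so lies in $W\setminus Z=W'$. Such an edge also leaves the cut.

In both cases, any other edge leaving $\pi^{-1}(Z)$ adds at most its weight. ∎

Let $X_a=\bigcup_{\kappa'\in W_a}X(S(\emptyset,\kappa'))$, with the union taken over colours. This is an $S_a$-cut, and (2) bounds its excess by $\alpha(\emptyset,W_a)$. Since $W_a$ is an upset, $X_a\cap U=\pi^{-1}(W_a)$.

By (1) and Lemma 4, each of the following cuts $X$ satisfies $\operatorname{exc}(X)+w(B)\le\eta$:

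- $P$ and $P\cap R$;
- $X_a\cap P$, when the tail of $a$ is upper;
- $X_a\cup(P\cap R)$, when the tail of $a$ is lower.

If $Z$ contains no port, the operations in the Claim move no terminal. For these cuts, (a) then gives $c(Z)\le\eta$, and (b) gives $c(Z)\ge-\eta$.

Put $\mu_\kappa(x)=c(\kappa,x)$ for upper classes, and $\mu_\kappa(x)=-c(\kappa,x)$ for lower classes. Applying (a) to $P$, with $Z$ a single vertex of class $0$, gives $\mu_0(x)\ge-\eta$.

Now take an arc $a=(\kappa\to\lambda)$ with relation $J$, and a set $Y\subseteq\Omega$. Let $Z$ consist of $Y$ in class $\kappa$ and $J(Y)$ in class $\lambda$. If $\kappa$ is upper, then $W_a\setminus Z$ is an upset and we use (a). If $\kappa$ is lower, then $W_a\cup Z$ is an upset and we use (b). Either way,
$$\mu_\kappa(Y)\le\mu_\lambda(J(Y))+\eta.$$

Going around cycle $i$ gives $\mu_0(Y)\le\mu_0(J_i(Y))+4\eta$. Lemma 7 therefore applies to the nonnegative function $\mu_0+\eta$, with $\varepsilon=(4+|\Omega|)\eta$. It follows that $\mu_0(o)\le2^{\mathrm{poly}}\eta$.

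Finally, apply (a) to $P$ with $Z=\{e,(0,o)\}$, and apply (b) to $R$ with $Z=\{e\}$. On adding the two bounds, $c(e)$ cancels. We obtain
$$\gamma_e\le\operatorname{exc}(P)+\operatorname{exc}(R)+2w(B)+\mu_0(o)\le2^{\mathrm{poly}}\eta.$$
This proves Proposition 8. ∎

### 5.6 Completing the proof

The coefficient vector of $D\eta-\gamma_e$ is computable in polynomial time. By Proposition 8, the inequality $D\eta-\gamma_e\ge0$ is valid exactly for no-inputs. This applies both to representable functions on $T$ and to terminal cut functions on $T\cup\{s,t\}$. Since EXP is closed under complement, part 1 follows.

For part 2 we use the Yudin–Nemirovskii theorem [GLS, Section 4.3]. Given a convex body with a membership oracle, an explicit inner ball and an outer radius, a linear function can be approximately optimized in oracle-polynomial time.

Each cone has an explicit inner ball. For terminal cut functions, use as coordinates the nonempty terminal sets $S$ that avoid $t$. The cone contains the functions
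$$[i\in S],\qquad |S\cap I|-[I\subseteq S]\quad(|I|\ge2).$$
The first is realized by the edge $it$. The second is realized by a star with unit edges to $I$ and an edge of weight $|I|-1$ to $t$. These functions form a basis, because the monomials $[I\subseteq S]$ do. For representable functions, add the constant function 1. The basis vectors have small integer entries. By Cramer's rule, their sum is the centre of an inner ball of radius $2^{-\mathrm{poly}}$.

Intersect the cone with a cube $[-2^{\mathrm{poly}},2^{\mathrm{poly}}]^{\dim}$ that is large enough to contain this ball and, for a yes-input, the function $f_G$. The minimum of $D\eta-\gamma_e$ on this body is $0$ for a no-input and at most $-1$ for a yes-input. A membership oracle distinguishes the two cases in polynomial time. ∎

## 6. Proof of Corollary 3

Take $r$ disjoint markets with unit quotas. Each has students $a,a'$ and schools $b,b'$, with preferences
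$$a:\ b\succ b',\qquad a':\ b'\succ b,\qquad b:\ a'\succ a,\qquad b':\ a\succ a'.$$
Agents from different markets find each other unacceptable. Each market has one rotation, and the stable matchings of the union correspond to all subsets of these $r$ rotations.

When all stable matchings are feasible, infinite capacities can be replaced by large finite ones. An objective then has an extended witness exactly when it is a representable function of the $r$ rotations. Theorems 1 and 2 give the lower bound and the hardness.

For the upper bound, take any instance and any extended witness. The smallest minimum cuts are monotone on the feasible sets of rotations. Merge auxiliary vertices that lie in the same ones. This decreases no cut value and preserves the optimum for every feasible set. Each membership pattern extends to a monotone Boolean function of $r$ variables, so the count in Section 2 applies. ∎

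The constant in the exponent of Theorem 1 remains undetermined. The results concern exact representation and do not settle the size of constant-factor approximate cut sparsifiers.
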